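\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\def\F{{\mathcal F}}
\def\R{{\mathbb R}}
\def\K{{\mathcal K}}
\def\N{{\mathcal N}}
\def\W{{\mathcal W}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\J{{\mathcal J}}
\def\PP{{\mathcal P}}
\def\BB{{\mathcal B}}
\def\DD{{\mathcal D}}
\def\eps{\epsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\Pin{\Phi^{\rm in}}

\begin{document}

\title[Exponentially accurate corrections, uniformly in time]
{Exponentially accurate corrections to mean field evolution of weakly interacting Bosons, uniformly in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grillakis, Machedon and Margetis approximated the evolution of weakly interacting Bosons with a Fock space error $C(1+t)^{1/2}N^{-1/2}$. Under their hypotheses, we show that $m-1$ further corrections reduce the error to $C^{m+1}\sqrt{m!}\,N^{-m/2}$, with $C$ independent of $t$, $m$ and $N$. The best choice of $m$ gives an error $Ce^{-cN}$ for all times, and both bounds are optimal up to the constants. The method allows potentials as large as $|x|^{-2}$. For the potentials $N^{3\beta}v(N^\beta x)$ it gives an error $C\exp(-cN^{1-\beta})$, for all times and all $0<\beta<1$.
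\end{abstract}

\maketitle

\section{Introduction}

In a Bose--Einstein condensate, most of a large number $N$ of particles share one wave function. If the interaction is weak, this function obeys the Hartree equation. An approximation of the many-body state in norm must also describe the particles that leave the condensate. The Fock space approach to this question goes back to Hepp \cite{Hepp} and to Ginibre and Velo \cite{GV79}; Rodnianski and Schlein \cite{RS} used it to obtain rates of convergence.

Grillakis, Machedon and Margetis \cite{GMM1,GMM2} described the excited particles by a pair excitation kernel. Their error estimate is useful for $t\ll N$. Here we ask how accurately the state can be described on the {\em whole} time axis. We prove that the expansion which begins with their approximation is accurate up to an error that is {\em exponentially small} in $N$, uniformly in $t$.

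We first fix notation, then recall what is known, and then state our results.

{\bf Fock space and mean field.}
Let $\F=\bigoplus_n\F_n$, where $\F_n=L^2_s(\R^{3n})$, and let $\Omega$ be the vacuum. The $n$-th slot of $\psi\in\F$ is $\psi^{(n)}$. The number operator is $\N$, and $\Pi_L$ is the projection onto $\F_{\le L}=\bigoplus_{n\le L}\F_n$. Inner products are antilinear on the left, and unmarked norms are those of $L^2$ or $\F$. We write $a^*(f)=\int fa_x^*\,dx$, $a(\bar f)=\int\bar fa_x\,dx$, and, for a symmetric kernel $k$,
\begin{gather*}
A(f)=a(\bar f)-a^*(f),\\
\PP(k)=\frac12\int k(x,y)a_x^*a_y^*\,dxdy,\qquad B(k)=\PP(k)^*-\PP(k).
\end{gather*}
For a real, even potential $v$, the Hamiltonian is the form sum
\[
H_N=\K+\frac1NV,\qquad \K=-\sum_j\Delta_{x_j},\qquad V=\sum_{i<j}v(x_i-x_j)
\]
in each slot. Its sign is opposite to that in \cite{GMM2}. The initial state is
\begin{equation}\label{data}
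\Psi_0=e^{-\sqrt NA(\phi_0)}e^{-B(k_0)}\Omega,\qquad \|\phi_0\|=1,\quad k_0\in L^2_s(\R^6).
\end{equation}
Let $\phi$ solve
\begin{equation}\label{hartree}
i\partial_t\phi+\Delta\phi=(v*|\phi|^2)\phi,\qquad \phi(0)=\phi_0,
\end{equation}
and put $\W(t)=e^{-\sqrt NA(\phi(t))}$. Then
\begin{gather}
\W^*a_xa_y\W=Z_2+\sqrt NZ_1+NZ_0,\label{shift}\\
Z_0=\phi(x)\phi(y),\qquad Z_1=\phi(x)a_y+\phi(y)a_x,\qquad Z_2=a_xa_y.\notag
\end{gather}
The quadratic, cubic and quartic parts of the interaction are the forms
\begin{equation}\label{Q}
Q_l=\sum_{i+j=l+2}Q_{ij}\quad(l=0,1,2),\qquad Q_{ij}=\frac12\int v(x-y)Z_i^*Z_j\,dxdy.
\end{equation}
The successive corrections solve
\begin{equation}\label{hier}
\begin{gathered}
i\partial_t\Phi_m=(\K+Q_0)\Phi_m+Q_1\Phi_{m-1}+Q_2\Phi_{m-2},\\
\Phi_0(0)=\Pin,\qquad \Phi_m(0)=0\quad(m\ge1),
\end{gathered}
\end{equation}
where $\Phi_{-1}=\Phi_{-2}=0$ and $\Pin=e^{-B(k_0)}\Omega$. They do not depend on $N$. With $\chi_0(t)=\int_0^tQ_{00}\,ds$, the error after $m$ terms is
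\[
E_m(N,t)=\Big\|e^{-itH_N}\Psi_0-e^{iN\chi_0(t)}\W(t)\sum_{j<m}N^{-j/2}\Phi_j(t)\Big\|.
\]

{\bf Earlier results.}
The equation for the kernel $k(t)$ in \cite{GMM1,GMM2} says that $e^{-B(k(t))}\Omega$ equals $\Phi_0(t)$ up to a phase. Thus Theorem 1.3 of \cite{GMM2} gives the following estimate.

\begin{theorem}[\cite{GMM2}]\label{old}
Let $v=\chi(|x|)/|x|\ge0$ with $\chi$ a smooth, decreasing cut-off. If $\phi_0$ lies in a sufficiently high Sobolev space and $x\phi_0\in L^2$, then $E_1(N,t)\le C(1+t)^{1/2}N^{-1/2}$.
\end{theorem}

Convergence that is uniform in time for dispersive solutions already appears in \cite{GV79}. X.~Chen \cite{Chen} proved a time-independent error estimate for three-body interactions. Nam, Rademacher and Soffer \cite{NRS} obtained the error $CN^{-1/2}$ for all times, for repulsive $v\in C_0^2$ and smooth factorized data.

Ginibre and Velo \cite{GV80} studied higher orders. They proved Borel summability of their expansion for bounded potentials, and showed that it is asymptotic for a class of unbounded ones. Bo{\ss}mann, Petrat, Pickl and Soffer \cite{BPPS} proved $N$-particle expansions with errors $C_m(t)N^{-m/2}$ for bounded potentials. Exponential bounds on the number of excitations are the subject of \cite{GRD}.

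For the potentials $N^{3\beta}v(N^\beta x)$, norm approximations with errors growing like a power of $t$ are given in \cite{GM} for $\beta<1/3$ and in \cite{Kuz,NN} for $\beta<1/2$. Boccato, Cenatiempo and Schlein \cite{BCS} reached all $\beta<1$, with constants that grow rapidly in time. We know of no earlier estimate, for any $\beta\ge0$, that is both exponentially small in a power of $N$ and uniform in $t$.

{\bf Main results of this paper.}

\begin{theorem}\label{main}
Suppose that $|x|^2v(x)$ is bounded, and that either
\begin{enumerate}
\item[(a)] $|x|^2v(x)\to0$ as $x\to0$, or
\item[(b)] $v\ge0$ and $\phi_0$, $k_0$ belong to $H^1$.
\end{enumerate}
Let $\phi\in C([0,\infty);L^2)$ solve \eqref{hartree} and satisfy, for some $\sigma>0$,
\begin{equation}\label{disp}
\int_0^\infty(1+t)^\sigma\big\||x|^{-2}*|\phi(t)|^2\big\|_\infty\,dt<\infty.
\end{equation}
Then \eqref{hier} has a global solution, unique in the class of Theorem \ref{coef}, and there is $C$ such that for all $m,N\ge1$
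\begin{equation}\label{gevrey}
\sup_{t\ge0}E_m(N,t)\le C^{m+1}\sqrt{m!}\;N^{-m/2}.
\end{equation}
In particular, for suitable $c,c'>0$ and $m=\lceil c'N\rceil$,
\[
\sup_{t\ge0}E_m(N,t)\le Ce^{-cN}.
\]
Condition \eqref{disp} holds for every $\phi_0\in H^1$ with $x\phi_0\in L^2$ if $v$ is radial, nonincreasing and $o(|x|^{-2})$ at infinity. Hence these conclusions hold under the hypotheses of Theorem \ref{old}.
\end{theorem}

The same method applies when the range of the potential shrinks with $N$.

\begin{theorem}\label{scaled}
Let $0<\beta<1$, and let $v\in C_0^1(\R^3)$ be radial and nonincreasing. Define $H_N$ with the potential $v_N=N^{3\beta}v(N^\beta\cdot)$. Let $\Psi_0$ be as in \eqref{data}, with $\phi_0\in H^2$ and $x\phi_0\in L^2$. Let $\phi$ solve \eqref{hartree} with the potential $w_N$ of \eqref{omega}. Let $k_N$ and $Q_l$ be given by \eqref{kN} and \eqref{QN}, and let $\Phi_j$ solve \eqref{hier} with $\Pin=e^{B(k_N(0))}e^{-B(k_0)}\Omega$. Put $\eps=N^{(\beta-1)/2}$. There are constants $C,N_0$ and real phases $\chi_N(t)$ such that, for $N\ge N_0$ and $m\ge1$,
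\[
\sup_{t\ge0}\Big\|e^{-itH_N}\Psi_0-e^{i\chi_N}\W e^{-B(k_N)}\sum_{j<m}\eps^j\Phi_j\Big\|\le C^{m+1}\sqrt{m!}\;\eps^m.
\]
For suitable $c,c'>0$ and $m=\lceil c'N^{1-\beta}\rceil$, the error is at most $C\exp(-cN^{1-\beta})$.
\end{theorem}

In the setting of \cite{GMM2}, Theorem \ref{main} cannot be improved even at a fixed time.

\begin{theorem}\label{lower}
Let $v\not\equiv0$ be as in Theorem \ref{old}, let $\phi_0\in H^1$, $x\phi_0\in L^2$, and $k_0=0$. For each sufficiently small $t>0$ there are $c,C>0$ such that
\[
\lim_{N\to\infty}N^{m/2}E_m(N,t)\ge c^m\sqrt{m!}\qquad(m\ge1),
\]
and $\inf_{m\ge1}E_m(N,t)\ge e^{-CN}$ for all large $N$.
\end{theorem}

\begin{remark}
The $N$-th slot of a coherent state has norm at least $cN^{-1/4}$. By projection, the exponential upper bounds therefore also hold for the data $\phi_0^{\otimes N}$. We do not claim that Theorem \ref{scaled} is optimal. Our results do not cover $\beta=1$ or the Coulomb potential without a cut-off.
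\end{remark}

The obstacle to uniformity in time is the quartic term, which contains no decaying factor $\phi$. Kato smoothing, applied pair by pair as in Iorio and O'Carroll \cite{IO}, makes this term a perturbation on $n$ excitations when $n^2\ll N$. An error $e^{-cN}$ requires $n$ of order $N$. We reach this range with a Lyapunov functional built from products of two-body Morawetz multipliers over {\em disjoint} pairs of particles.

The proof draws on several older ideas: many-body positive commutators \cite{Lavine}, Doi's exponential weights \cite{Doi}, the use of Kato smoothing in mean field limits \cite{FKS,GMM1}, and optimal truncation as in Hagedorn and Joye \cite{HJ}. The kernel $k_N$ and the modified Hartree equation in Theorem \ref{scaled} are variants of those in \cite{BOS,BCS}.

Section \ref{sec:decay} treats the Hartree equation. Section \ref{sec:apr} contains the main a priori estimate, and Section \ref{sec:ex} uses it to construct the corrections. Theorems \ref{main}, \ref{scaled} and \ref{lower} are proved in Sections \ref{sec:err}, \ref{sec:B} and \ref{sec:low}. The Appendix computes one matrix element of the first correction.

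\section{Decay estimates for the Hartree equation}\label{sec:decay}

Let $\phi$ be a normalized $H^1$ solution of \eqref{hartree} with a potential $w\in L^1+L^\infty$ in place of $v$. Put $\rho=|\phi|^2$ and $g=\frac{x}{|x|}*\rho$. The interaction Morawetz identity \cite[Proposition 2.2]{GV10} gives
\begin{equation}\label{mor}
c\int_0^T\|\phi\|_4^4\,dt+\int_0^TP_w\,dt\le C\sup_t\|\phi\|_{H^1},
\end{equation}
where
\[
P_w=-\frac12\int\rho(y)\rho(z)\nabla w(y-z)\cdot(g(y)-g(z))\,dydz,
\]
and $P_w\ge0$ if $w$ is radial and nonincreasing. We also use the Strichartz estimates, including the Lorentz endpoint $L^2_tL^{6,2}_x$ \cite{KT}.

The operator $\Theta=x+2it\nabla=2it\,e^{i|x|^2/4t}\nabla e^{-i|x|^2/4t}$ commutes with $i\partial_t+\Delta$, and
\[
\Theta\big((w*\rho)\phi\big)=(w*\rho)\Theta\phi+\big(w*(\bar\phi\,\Theta\phi-\phi\,\overline{\Theta\phi})\big)\phi.
\]
By Cauchy--Schwarz, the $L^2$ norm of this is at most $3\||w|*\rho\|_\infty\|\Theta\phi\|$. Thus, if $x\phi_0\in L^2$, the Gronwall and Strichartz inequalities show that
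\begin{equation}\label{gal}
\int_0^\infty\||w|*\rho\|_\infty\,dt\le C\quad\Longrightarrow\quad\|\Theta\phi\|_{L^\infty L^2\cap L^2L^6}\le C'.
\end{equation}

\begin{proposition}\label{decayA}
Let $\phi_0\in H^1$ and $x\phi_0\in L^2$. Let $v$ be radial and nonincreasing, with $|x|^2v$ bounded and tending to zero at infinity. Then $\||x|^{-2}*|\phi(t)|^2\|_\infty\le C(1+t)^{-2}$.
\end{proposition}

\begin{proof}
By Hardy's inequality the nonlinearity is locally Lipschitz on $H^1$. Conservation of energy makes $\phi$ global and bounded in $H^1$. With \eqref{mor}, this gives $\phi\in L^8L^4$. Write $v=v_1+v_2$, with $|v_1|\le\eta|x|^{-2}$ and $v_2\in L^1$. Place the two parts of the nonlinearity in $L^2L^{6/5,2}$ and $L^{4/3}L^{3/2}$. On any bounded interval $I$ we get
\[
\|\phi\|_{L^2(I)L^{6,2}}\le C+C\big(\eta+\|v_2\|_1\|\phi\|^2_{L^8(I)L^4}\big)\|\phi\|_{L^2(I)L^{6,2}}.
\]
Choose $\eta$ small, and divide $[0,\infty)$ into finitely many intervals on which the $L^8L^4$ norm is small. It follows that $\phi\in L^2L^{6,2}$. Since $\||x|^{-2}*\rho\|_\infty\le C\|\phi\|_{L^{6,2}}^2$, we may apply \eqref{gal}. Finally, Hardy's inequality bounds $\||x|^{-2}*\rho\|_\infty$ both by $4\|\nabla\phi\|^2$ and by $t^{-2}\|\Theta\phi\|^2$.
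\end{proof}

Now let $v_N$ be as in Theorem \ref{scaled}, and put $\lambda=N^\beta$. Define $\omega$ and $w_N$ by
\begin{equation}\label{omega}
(2-2\Delta)\omega=w_N,\qquad w_N=v_N(1-\omega/N).
\end{equation}
The kernel of $(2-2\Delta)^{-1}$ is $e^{-|x|}/8\pi|x|$, and its convolution with $v_N$ is at most $C\lambda$. For large $N$, a contraction in $L^\infty$ therefore gives a real, radial solution with $0\le w_N\le2v_N$. The convolution formula yields
\begin{equation}\label{omegab}
|\omega|\le C\lambda,\qquad\|\omega\|\le C,\qquad|\nabla\omega|\le C\min(\lambda^2,|x|^{-2})e^{-|x|/2}.
\end{equation}

\begin{proposition}\label{decayB}
For $\phi$ as in Theorem \ref{scaled}, uniformly for large $N$,
\[
\sup_{t\ge0}\|\phi\|_{H^2}+\int_0^\infty(1+t)^{1/8}\|\phi\|_\infty\,dt\le C.
\]
\end{proposition}

\begin{proof}
The energy bounds $\phi$ in $H^1$. Hence $\|\nabla g\|_\infty\le C\||x|^{-1}*\rho\|_\infty\le C$, and
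\[
|P_{w_N-v_N}|\le C\big\||x|\nabla(w_N-v_N)\big\|_1\|\phi\|_4^4\le C\frac\lambda N\|\phi\|_4^4.
\]
This term can be absorbed in \eqref{mor}, while $P_{v_N}\ge0$. So $\|\phi\|_{L^8L^4}\le C$. The H\"older and Gagliardo--Nirenberg inequalities give
\[
\|(w_N*\rho)\phi\|_{W^{2,3/2}}\le C\|\phi\|_4^2\|\phi\|_{W^{2,6}}.
\]
The subdivision argument above now bounds $\phi$ in $L^\infty H^2\cap L^2W^{2,6}$, and thus in $L^2L^\infty$. Therefore \eqref{gal} applies. For $t\ge1$, use $\|\phi\|_\infty\le Ct^{-1}\|\Theta\phi\|^{1/2}\|\Theta\phi\|_6^{1/2}$ and H\"older's inequality in time.
\end{proof}

\section{A priori estimates}\label{sec:apr}

We work with a class of generators that covers both Theorem \ref{main} and Theorem \ref{scaled}. Fix $0<\sigma<1$, $\Lambda\ge1$, and a function $b$ such that
\[
b(t)\ge(1+t)^{-2},\qquad\int_0^\infty(1+t)^\sigma b(t)\,dt\le\Lambda.
\]
Write $x_{ij}=x_i-x_j$. For $f\in\F_n$ set
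\[
\|f\|_t^2=b(t)\|f\|^2+\big\||x_{12}|^{-1}f\big\|^2=\int\varrho_n|f|^2,\quad
\varrho_n=b+\tbinom n2^{-1}\sum_{i<j}|x_{ij}|^{-2}.
\]
Terms involving pairs are omitted when $n<2$.

A sesquilinear form $h_{pq}$ on $\F_p\times\F_q$ defines a normal ordered monomial, whose matrix element between $\xi$ and $\psi$ is
\[
\sum_{n\ge0}\frac{\sqrt{(n+p)!\,(n+q)!}}{n!}\,h_{pq}\big(\xi^{(n+p)},\psi^{(n+q)}\big).
\]
Here $h_{pq}$ acts on the first $p$ and $q$ variables, and the $L^2$ inner product is taken in the last $n$. We call $(Q_0,Q_1,Q_2)$ {\em admissible} if each $Q_l(t)$ is a sum over $p+q\le l+2$ of such monomials, measurable in $t$, with
\begin{equation}\label{adm}
h_{pq}(f,g)=\overline{h_{qp}(g,f)},\qquad|h_{pq}(f,g)|\le\Lambda\|f\|_t\|g\|_t.
\end{equation}
Since these are Hilbert norms, the bound extends to functions of $p$ and $q$ variables with values in a Hilbert space. We assume admissibility through Proposition \ref{compare}, and put
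\[
Q(\eps)=Q_0+\eps Q_1+\eps^2Q_2.
\]
Constants depend on $b$ and the $Q_l$ only through $\Lambda$ and $\sigma$.

We begin with a bounded, scale invariant Morawetz multiplier.

\begin{lemma}\label{mult}
There is an operator $J\ge0$ on $L^2(\R^3)$, commuting with the reflection $x\mapsto-x$, such that
\begin{equation}\label{Jcomm}
2\Im\la Jf,-\Delta f\ra\le-\big\||x|^{-1}f\big\|^2\qquad(f\in H^2).
\end{equation}
Its norms on $L^2$ and on $L^2(|x-y|^{-2}dx)$, $y\in\R^3$, are at most an absolute constant $C_0$.
\end{lemma}

\begin{proof}
Let $r=|x|$ and $\vartheta=r-\log(1+r)$. The multiplier $\vartheta'=r/(1+r)$ is that of Rodnianski's appendix to \cite{St}. We have
\[
|\nabla\vartheta|\le1,\qquad\nabla^2\vartheta\ge(1+r)^{-2},\qquad-\Delta^2\vartheta=\frac{2r+8}{r(1+r)^4}\ge0.
\]
For $\nu\in2^{\mathbb Z}$ let
$\Gamma_\nu=-i\nu^{-1}\big((\nabla\vartheta)(\nu x)\cdot\nabla+\nabla\cdot(\nabla\vartheta)(\nu x)\big)$,
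and let $P_\nu$ be real, radial, smooth Littlewood--Paley multipliers with sum one. For $h=P_1f$, the virial identity gives
\[
2\Im\la\Gamma_1h,-\Delta h\ra\ge4\|(1+r)^{-1}\nabla h\|^2.
\]
We can write $h=\sum_jK_j*\partial_jh$ with Schwartz functions $K_j$, and $|K_j|*|x|^{-2}\le C(1+r)^{-2}$. By Cauchy--Schwarz, the right side is thus at least $c\||x|^{-1}h\|^2$. By scaling, the resulting lower bound also holds for $\Gamma_\nu$ and $h=P_\nu f$.

The weights $1$ and $|x-y|^{\pm2}$ lie in $A_2(\R^3)$, uniformly in $y$. For each of them the weighted Littlewood--Paley theorem \cite{Kurtz} gives $\sum\|P_\nu f\|^2\asymp\|f\|^2$ and $\sum\|\nu^{-1}\nabla P_\nu f\|^2\le C\|f\|^2$ in the weighted norm. Put $J_0=-\sum P_\nu\Gamma_\nu P_\nu$. Cauchy--Schwarz with dual weights shows that $J_0$ is bounded on the stated spaces. Summing over $\nu$ gives $2\Im\la J_0f,-\Delta f\ra\le-c\||x|^{-1}f\|^2$. Take $J=(J_0+\|J_0\|)/c$.
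\end{proof}

For a pair $e=\{i,j\}$, let $J_e$ be $J$ acting in $x_e=x_{ij}$, with $x_i+x_j$ and the other variables fixed. Then \eqref{Jcomm} holds for $J_e$, $-\Delta_{x_i}-\Delta_{x_j}$ and $|x_e|^{-1}$. Moreover,
\begin{equation}\label{Jw}
\big\||x_{e'}|^{-1}J_ef\big\|\le C_0\big\||x_{e'}|^{-1}f\big\|\qquad\text{for {\em all} pairs }e,e'.
\end{equation}
Indeed, if $e$ and $e'$ share exactly one label, then $|x_{e'}|=|x_e-y|/2$, where $y$ depends only on the fixed variables. The other cases are immediate. On $\F_n$ put $\J=\binom n2^{-1}\sum_eJ_e$.

Let $\X$ consist of the continuous $\F_n$-valued functions, and $\Y$ of the symmetric functions, for which the following norms are finite:
\[
\|\psi\|_\X^2=\sup_{t\ge0}\|\psi\|^2+\int_0^\infty\|\psi\|_t^2\,dt,\qquad
\|F\|_\Y^2=\int_0^\infty\!\!\int\varrho_n^{-1}|F|^2\,dxdt.
\]
By Hardy's inequality, $\Y\subset L^1_{\rm loc}H^{-1}$. Equations are understood slot by slot, through Duhamel's formula. By \eqref{adm} and duality,
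\begin{equation}\label{QXY}
\|(Q_l\psi)^{(n)}\|_\Y\le C(n+1)^2\sum_{|n'-n|\le4}\|\psi^{(n')}\|_\X.
\end{equation}

\begin{lemma}\label{free}
Let $i\partial_t\psi=\K\psi+F$ with $\psi(0)\in\F_n$ and $F\in\Y$. Then $\|\psi\|_\X\le C(\|\psi(0)\|+\|F\|_\Y)$ and, in integrated form,
\begin{equation}\label{Jineq}
\frac d{dt}\la\psi,\J\psi\ra+\big\||x_{12}|^{-1}\psi\big\|^2\le2\Im\la\J\psi,F\ra.
\end{equation}
\end{lemma}

\begin{proof}
If $\psi(0)$ and $F$ are smooth and compactly supported, \eqref{Jineq} follows from \eqref{Jcomm}. Add $\frac d{dt}\|\psi\|^2=2\Im\la\psi,F\ra$, and use \eqref{Jw} and $\int b\le\Lambda$. This gives $\|\psi\|_\X^2\le C\|\psi(0)\|^2+C\|\psi\|_\X\|F\|_\Y$. The general case follows by density.
\end{proof}

The same approximation justifies the differential identities and inequalities below, in integrated form.

We now construct the Lyapunov functional. A {\em matching} $\pi$ of a finite set $I$ of labels is a possibly empty collection of disjoint pairs in $I$. The factors of $J_\pi=\prod_{e\in\pi}J_e$ commute, so $J_\pi\ge0$. Define
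\[
M_I(\mu)=\sum_\pi\mu^{|\pi|}J_\pi,\qquad G_n=e^{\kappa(n+1)}M_{\{1,\dots,n\}}\Big(\frac\kappa{n+1}\Big).
\]
On functions of more than $n$ variables, $1\otimes G_n$ acts on the last $n$.

\begin{lemma}\label{weight}
For sufficiently small $\kappa>0$, the following hold with absolute constants.
\begin{enumerate}
\item $G_n\ge e^{\kappa(n+1)}$ and $\partial_\kappa G_n\ge(n+1)G_n$. The norm of $G_n$ with respect to $\|\cdot\|$ or $\|\cdot\|_t$ is at most $e^{C\kappa(n+1)}$.
\item For $p\le4$,
\[
G_{n+p}=(1\otimes G_n)^{1/2}(1+R_{n,p})(1\otimes G_n)^{1/2},
\]
where $R_{n,p}$ has norm at most $C\kappa$ on $L^2$ and, if $p\ge2$, on $L^2(|x_{12}|^{-2})$. In particular, $1\otimes G_n\le2G_{n+p}$.
\item For $n\ge2$ and $\psi\in\F_n\cap H^2$,
\[
2\Im\la G_n\psi,\K\psi\ra\le-c_0\kappa(n+1)\big\||x_{12}|^{-1}(1\otimes G_{n-2})^{1/2}\psi\big\|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
All summands are nonnegative, so $1\le M_{I'}\le M_I$ for $I'\subset I$. Hence
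\[
0\le\partial_\mu M_I=\sum_eJ_eM_{I\setminus e}\le C_0|I|^2M_I.
\]
Gronwall's inequality, applied to each expectation, gives
\begin{equation}\label{mu}
e^{-C_0|I|^2(\mu-\mu')}M_I(\mu)\le M_I(\mu')\le M_I(\mu)\qquad(0\le\mu'\le\mu).
\end{equation}
Also $\sum_\pi(C_0\mu)^{|\pi|}\le e^{C_0\mu|I|^2}$. These facts and \eqref{Jw} prove (1).

For (2), let $I$ be the last $n$ labels, $\mu=\kappa/(n+1)$ and $\mu'=\kappa/(n+p+1)$. Separating the pairs that meet $\{1,\dots,p\}$, we have
\[
M_{\{1,\dots,n+p\}}(\mu')=M_I(\mu')+{\sum_\pi}'(\mu')^{|\pi|}J_\pi M_{I\setminus\pi}(\mu').
\]
The sum is over nonempty matchings all of whose pairs meet $\{1,\dots,p\}$, and $I\setminus\pi$ consists of the labels of $I$ not used by $\pi$. Here $|\pi|\le4$ and $\sum'(\mu')^{|\pi|}\le(1+\kappa)^p-1\le C\kappa$.

Let $s=1$ or, if $p\ge2$, $s=|x_{12}|^{-1}$. The operator $M_{I\setminus\pi}(\mu')$ commutes with $J_\pi$ and $s$, and is at most $M_I(\mu)$. By \eqref{Jw},
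\[
|\la f,J_\pi M_{I\setminus\pi}(\mu')g\ra|\le C\|s^{-1}M_I(\mu)^{1/2}f\|\,\|sM_I(\mu)^{1/2}g\|.
\]
Since $n^2(\mu-\mu')\le4\kappa$, \eqref{mu} gives the same bound for $M_I(\mu')-M_I(\mu)$, with constant $C\kappa$. As $e^{\kappa p}=1+O(\kappa)$, this proves (2).

For (3), a particle not used by $\pi$ contributes nothing to $\Im\la J_\pi\psi,\K\psi\ra$. For each $e\in\pi$, apply \eqref{Jcomm} to $J_{\pi\setminus\{e\}}^{1/2}\psi$. Summing over $\pi$, with $I=\{1,\dots,n\}$, we get
\[
2\Im\la M_I(\mu)\psi,\K\psi\ra\le-\mu\sum_e\big\||x_e|^{-1}M_{I\setminus e}(\mu)^{1/2}\psi\big\|^2.
\]
The $\binom n2$ terms are equal by symmetry. Take $\mu=\kappa/(n+1)$ and use \eqref{mu}.
\end{proof}

For Fock vectors write $\|\psi\|_\alpha=\sum_ne^{\alpha n}\|\psi^{(n)}\|$, and define $\|\cdot\|_{\X,\alpha}$ and $\|\cdot\|_{\Y,\alpha}$ in the same way. Our main a priori estimate allows {\em complex} $\eps$, for which there is no conservation law.

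\begin{theorem}\label{apriori}
For each $\alpha>0$ there are $\alpha'\in(0,\alpha]$, $r\in(0,1]$ and $C$ with the following property. Let $L\ge1$ and $|\eps|\le r/\sqrt L$. Suppose that $\psi=\Pi_L\psi$ has slots in $\X$, that $F=\Pi_LF$ has slots in $\Y$, and that
\begin{equation}\label{trunc}
i\partial_t\psi=\K\psi+\Pi_LQ(\eps)\psi+F.
\end{equation}
Then $\|\psi\|_{\X,\alpha'}\le C(\|\psi(0)\|_\alpha+\|F\|_{\Y,\alpha})$.
\end{theorem}

\begin{proof}
Let $G=\bigoplus G_n$, with a decreasing $\kappa=\kappa(t)$ to be chosen. Put
\begin{gather*}
e_n=\la\psi^{(n)},G_n\psi^{(n)}\ra,\qquad d_n=\big\||x_{12}|^{-1}(1\otimes G_{n-2})^{1/2}\psi^{(n)}\big\|^2,\\
\BB=b\sum_n(n+1)e_n,\qquad\DD=\sum_n(n+1)d_n.
\end{gather*}
Let $f_{n,p}=\sqrt{(n+p)!/n!}\,(1\otimes G_n)^{1/2}\psi^{(n+p)}$. Regard it as a function of $p$ variables with values in $\F_n$, and let $z_{n,p}$ be its norm $\|\cdot\|_t$ in that sense. Lemma \ref{weight}(2) gives
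\begin{equation}\label{z}
z_{n,p}^2\le C(n+1)^p\big(b\,e_{n+p}+1_{p\ge2}\,d_{n+p}\big).
\end{equation}
It also shows that
\[
\la G\psi,Q_l\psi\ra=\sum_{p+q\le l+2}\sum_nh_{pq}\big((1+R_{n,p})f_{n,p},f_{n,q}\big).
\]
For $l=1,2$, \eqref{z} bounds this by $CL^{l/2}(\BB+\DD)$. For $l=0$, the sum without the operators $R_{n,p}$ is real, by \eqref{adm}. Since $p+q\le2$, at most one factor of $z_{n,p}z_{n,q}$ involves $d$. Thus
\[
|\Im\la G\psi,Q_0\psi\ra|\le C\kappa\,\BB^{1/2}(\BB+\DD)^{1/2}.
\]
By parts (1) and (3) of Lemma \ref{weight},
\begin{align*}
\frac d{dt}\la\psi,G\psi\ra\le{}&\frac{\dot\kappa}b\BB-c_0\kappa\DD+C\kappa\,\BB^{1/2}(\BB+\DD)^{1/2}\\
&+Cr(\BB+\DD)+2|\la G\psi,F\ra|.
\end{align*}
Choose $\kappa(t)=\kappa_0\exp(-C_1\int_0^tb)$, with $C_1$ large and $\kappa_0$ small compared with $\min(1,\alpha)$. Then $\kappa\ge\kappa_\infty:=\kappa_0e^{-C_1\Lambda}$. Choose $r$ small compared with $\kappa_\infty$. We obtain
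\[
\frac d{dt}\la\psi,G\psi\ra+\frac{c_0\kappa_\infty}2\DD\le2|\la G\psi,F\ra|.
\]
Let $E=\max_ne^{\kappa_\infty n/2}\|\psi^{(n)}\|_\X$. Integration and Lemma \ref{weight}(1) give $E^2\le C\|\psi(0)\|_\alpha^2+CE\|F\|_{\Y,\alpha}$. The theorem follows with $\alpha'=\kappa_\infty/4$.
\end{proof}

\section{The existence theorem for equation \eqref{hier}}\label{sec:ex}

\begin{proposition}
For $|\eps|<r/\sqrt L$, data in $\F_{\le L}$, and $F=\Pi_LF$ with slots in $\Y$, equation \eqref{trunc} has a unique solution $\psi=\Pi_L\psi$ with slots in $\X$. It is analytic in $\eps$.
\end{proposition}

\begin{proof}
Let $D:\Y\to\X$ solve the equation of Lemma \ref{free} with zero data. By \eqref{QXY}, $T=D\Pi_LQ(\eps)$ is bounded on the sum of the spaces $\X$ with $n\le L$. Suppose $(1-sT)\psi=g$ with $0\le s\le1$. Then $\psi-g$ solves \eqref{trunc} with $sQ$ in place of $Q$, zero data, and $F=s\Pi_LQ(\eps)g$. Theorem \ref{apriori} gives $\|\psi\|_{\X,0}\le C_L\|g\|_{\X,0}$, uniformly in $s$. By the method of continuity, $1-T$ is invertible. Its inverse is analytic in $\eps$, because $T$ is a polynomial in $\eps$.
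\end{proof}

From now on assume that $\|\Pin\|_\alpha\le\Lambda$ for a fixed $\alpha>0$. Let $\psi_L(\eps)$ solve \eqref{trunc} with $F=0$ and data $\Pi_L\Pin$. By Theorem \ref{apriori},
\begin{equation}\label{tail}
\|\psi_L(\eps)^{(n)}\|_\X\le Ce^{-\alpha'n}.
\end{equation}

\begin{theorem}\label{coef}
The system \eqref{hier} has a unique solution in which each $\Phi_m$ has finite norm $\|\cdot\|_{\X,\gamma}$ for some $\gamma>0$. For one $\gamma$ independent of $m$,
\begin{equation}\label{coefb}
\|\Phi_m\|_{\X,\gamma}\le C^{m+1}\sqrt{m!}.
\end{equation}
If $\theta>0$ is fixed and sufficiently small, $0<\eps\le\sqrt\theta$, and $L=\lfloor\theta\eps^{-2}\rfloor$, then
\begin{equation}\label{rem}
\sup_{t\ge0}\Big\|\psi_L(\eps)-\sum_{j<m}\eps^j\Phi_j\Big\|\le C^{m+1}\sqrt{m!}\,\eps^m\qquad(m\ge1).
\end{equation}
\end{theorem}

\begin{proof}
Put $\xi_1=\psi_1$ and $\xi_\ell=\psi_\ell-\psi_{\ell-1}$. For $\ell\ge2$, $\xi_\ell$ solves \eqref{trunc} with $L=\ell$, data $(\Pin)^{(\ell)}$, and $F=(Q(\eps)\psi_{\ell-1})^{(\ell)}$. The data and $F$ lie in the $\ell$-th slot. By \eqref{QXY} and \eqref{tail}, their norms are at most $C\ell^2e^{-\alpha'\ell}$. Apply Theorem \ref{apriori} again, with $\alpha'/2$ in place of $\alpha$. After decreasing $r$, we find $\gamma,c>0$ such that
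\[
\|\xi_\ell(\eps)\|_{\X,\gamma}\le Ce^{-c\ell}\qquad\text{for }|\eps|\le r/\sqrt\ell.
\]
By Cauchy's estimate, the Taylor coefficients satisfy
\[
\|\xi_{\ell,m}\|_{\X,\gamma}\le Ce^{-c\ell}(\sqrt\ell/r)^m.
\]
Since $\ell^m\le m!\,c^{-m}e^{c\ell}$, we have
\begin{equation}\label{sum}
\sum_\ell e^{-c\ell}\ell^{m/2}\le C^{m+1}\sqrt{m!}.
\end{equation}
Thus $\Phi_m=\sum_\ell\xi_{\ell,m}$ satisfies \eqref{coefb}. It is the limit of the $m$-th Taylor coefficient of $\psi_L$ as $L\to\infty$. By \eqref{QXY} and Lemma \ref{free}, we may pass to the limit in the equations for these coefficients, and we get \eqref{hier}. Uniqueness follows by induction on $m$: in the stated class, solutions of $i\partial_t\psi=(\K+Q_0)\psi$ have constant norm.

For $\ell\le L$ we have $\eps\sqrt\ell/r\le1/2$, provided $\theta\le r^2/4$. The Taylor remainder of $\xi_\ell$ is then at most $Ce^{-c\ell}(\eps\sqrt\ell/r)^m$. For $\ell>L$ we have $\eps\sqrt{\ell/\theta}\ge1$, so
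\[
\sum_{j<m}\eps^j\|\xi_{\ell,j}\|_{\X,\gamma}\le Cm\,e^{-c\ell}\big(\eps\sqrt{\ell/\theta}\big)^m.
\]
Summing these two bounds with \eqref{sum} proves \eqref{rem}.
\end{proof}

\section{Estimates for error terms}\label{sec:err}

The truncation error is small in $\Y$, so we need a global smoothing estimate for the exact solution. The first part of the next proof derives one from a local estimate.

\begin{proposition}\label{compare}
Let $0<\eps\le1$. Suppose that $\Phi\in C([0,\infty);\F)$ has constant norm at most one, that its slots lie in $\X$ on bounded intervals, and that $i\partial_t\Phi=(\K+Q(\eps))\Phi$. Put $\delta_n=\||x_{12}|^{-1}\Phi^{(n)}\|$, and assume
\begin{equation}\label{local}
\int_0^T\delta_n^2\,dt\le\Lambda\eps^{-\Lambda}(1+T)\qquad(T\ge0,\ n\le\eps^{-2}).
\end{equation}
Then, for all $m\ge1$,
\[
\sup_{t\ge0}\Big\|\Phi-\sum_{j<m}\eps^j\Phi_j\Big\|\le\|\Phi(0)-\Pin\|+C^{m+1}\sqrt{m!}\,\eps^m.
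\]
\end{proposition}

\begin{proof}
By \eqref{coefb} we may assume that $\eps$ is small. Apply \eqref{Jineq} to $\Phi^{(n)}$, for $2\le n\le2\theta\eps^{-2}$. The monomial with $p=q=2$ contributes
\[
2\eps^2n(n-1)\,\Im h_{22}(\J\Phi^{(n)},\Phi^{(n)}).
\]
In $\J$, the pairs disjoint from $\{1,2\}$ give real terms, and there are fewer than $2n$ other pairs. The contribution is therefore at most $C\eps^2n(b+\delta_n^2)$, and the term $\delta_n^2$ is absorbed if $\theta$ is small. Every other monomial has $\min(p,q)\le1$, so it carries a factor $b^{1/2}$. Hence
\[
\int_0^T\delta_n^2\,dt\le C\eps^{-4}\Big(1+\sum_{|n'-n|\le4}\int_0^Tb^{1/2}\delta_{n'}\,dt\Big).
\]
If $\int_0^T\delta_{n'}^2\le K(1+T)^s$ for all $T$, a dyadic decomposition gives
\[
\int_0^Tb^{1/2}\delta_{n'}\,dt\le CK^{1/2}\sum_{1\le2^j\le1+T}2^{j(s-\sigma)/2}.
\]
So, at the cost of four slots and a power of $\eps^{-1}$, we may replace $s$ by $s/2$, or by $0$ if $s<\sigma$. Start from \eqref{local} and let $L=\lfloor\theta\eps^{-2}\rfloor$. After a number of steps that depends only on $\sigma$, we have
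\begin{equation}\label{global}
\|\Phi^{(n)}\|_\X\le C\eps^{-C}\qquad(n\le L+4).
\end{equation}

For real $\eps$ the norm of $\psi_L$ is constant, and
\[
\frac d{dt}\la\psi_L,\Phi\ra=-i\la(1-\Pi_L)Q(\eps)\psi_L,\Phi\ra.
\]
Only the slots $L+1,\dots,L+4$ occur on the right. By \eqref{QXY}, \eqref{tail} and \eqref{global}, the integral of its modulus over $[0,\infty)$ is at most $C\eps^{-C}e^{-\alpha'L}$. Therefore
\[
\sup_{t\ge0}\|\Phi-\psi_L\|\le\|\Phi(0)-\Pin\|+Ce^{-c/\eps^2}.
\]
Now use \eqref{rem} and $e^{-c/\eps^2}\le C^m\sqrt{m!}\,\eps^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\eps=N^{-1/2}$ and $b=\||x|^{-2}*|\phi|^2\|_\infty+(1+t)^{-2}$. We may assume $\sigma<1$.

{\em Admissibility.} The kernels of $Z_0$, $Z_1$ and $Z_2$ are the maps $g\mapsto g\,\phi\otimes\phi$ on $\F_0$, $g\mapsto\phi\otimes g+g\otimes\phi$ on $\F_1$, and the identity on $\F_2$. Each image has norm at most $2\|g\|_t$ in $L^2(|x-y|^{-2})$. So the forms \eqref{Q} are admissible. If $s_j$ are the singular values of $k_0$, diagonalization gives
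\begin{equation}\label{gauss}
\|e^{s\N}e^{-B(k_0)}\Omega\|^2=\prod_j\big(1-(e^{4s}-1)\sinh^2s_j\big)^{-1/2}
\end{equation}
for small $s$. Thus $\|\Pin\|_\alpha\le C$, with $\alpha$ and $C$ depending only on $\|k_0\|$.

{\em Removal of large particle numbers.} We have $\|(1-\Pi_N)\Pin\|\le Ce^{-\alpha N}$. For $\xi\in\F_{\le N}$,
\[
\|\N^N\W(0)\xi\|=\big\|\big(\N+\sqrt N(a(\bar\phi_0)+a^*(\phi_0))+N\big)^N\xi\big\|\le(6N)^N\|\xi\|.
\]
Hence $\|(1-\Pi_{12N})\Psi_0\|\le Ce^{-cN}$. It suffices to apply Proposition \ref{compare} to
\[
\Phi=e^{-iN\chi_0}\W^*\Psi,\qquad\Psi=e^{-itH_N}\Pi_{12N}\Psi_0.
\]

{\em Local smoothing.} In both cases (a) and (b), the form domain of $H_N$ in each slot is $H^1$. We claim that
\begin{equation}\label{ls}
\int_0^T\!\!\int|x-y|^{-2}\|a_xa_y\Psi\|^2\,dxdydt\le CN^2(1+T).
\end{equation}
In case (b), Hardy's inequality gives $\K\le H_N\le C\K$ on $\F_{\le12N}$. Thus $\la\Psi,\K\Psi\ra\le CN$ for all $t$, and another use of Hardy's inequality proves \eqref{ls}.

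In case (a), write $v=v_1+v_2$, with $|v_1|\le\eta|x|^{-2}$ and $v_2$ bounded. Apply \eqref{Jineq} to an $H^1$ solution $\psi$ in a slot $n\le12N$, with $F=V\psi/N$. Disjoint pairs again contribute nothing, so the right side is at most
\[
\frac{4nC_0}N\Big(\eta\big\||x_{12}|^{-1}\psi\big\|^2+\|v_2\|_\infty\|\psi\|^2\Big).
\]
For small $\eta$ this gives $\int_0^T\||x_{12}|^{-1}\psi\|^2dt\le C(1+T)\|\psi(0)\|^2$. This estimate and Duhamel's formula extend to $L^2$ data by density, which proves \eqref{ls}.

Since $\W Z_2\W^*=Z_2-\sqrt NZ_1+NZ_0$, estimate \eqref{ls} also holds for $\Phi$. This gives \eqref{local}, and puts all slots of $\Phi$ in $\X$ on bounded intervals.

{\em The equation for $\Phi$.} Let $\xi=e^{-it\K}\xi_0$ with $\xi_0\in\F_n$, and let
\[
\Xi=e^{iN\chi_0}\W\xi=e^{iN\chi_0}e^{-it\K}e^{-\sqrt NA(e^{-it\Delta}\phi)}\xi_0.
\]
By \eqref{disp}, $e^{-it\Delta}\phi$ is absolutely continuous in $L^2$. The Weyl relations and \eqref{hartree} give
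\[
(i\partial_t-\K)\Xi=e^{iN\chi_0}\W\big(\sqrt N(Q_{10}+Q_{01})+NQ_{00}\big)\xi.
\]
The right side has norm at most $C_{N,\xi_0}b(t)$, so its slots lie in $\Y$. We may therefore differentiate $\la\xi,\Phi\ra=\la\Xi,\Psi\ra$. Using \eqref{shift}, we get
\[
i\frac d{dt}\la\xi,\Phi\ra=\frac1N\la\Xi,V\Psi\ra-\la(i\partial_t-\K)\Xi,\Psi\ra=\la\xi,Q(\eps)\Phi\ra.
\]
This is the required equation.

Proposition \ref{compare} now gives \eqref{gevrey}. The exponential bound follows from $m!\le m^m$. The last assertion of the theorem is Proposition \ref{decayA}.
\end{proof}

\section{The operator $e^{B}$ and the potentials $v_N$}\label{sec:B}

For the potential $v_N$, the pair creation term does not satisfy \eqref{adm} uniformly in $N$. We remove its singular part by conjugation. Recall that $\lambda=N^\beta$, so that $\eps^2=\lambda/N$. Let $b=\|\phi\|_\infty+(1+t)^{-2}$. By Proposition \ref{decayB}, $b$ is bounded and has the integrability required in Section \ref{sec:apr}, with $\sigma=1/8$. Define
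\begin{equation}\label{kN}
k=k_N(t,x,y)=-\omega(x-y)\phi(t,x)\phi(t,y),
\end{equation}
and put $B=B(k)$ and $S=i\partial_t+\Delta_x+\Delta_y$.

\begin{lemma}\label{Sk}
We have $Sk=w_N(x-y)\phi(x)\phi(y)+f$, where $\|f\|\le Cb$. In particular, the operator with kernel $Sk$ has norm at most $Cb$.
\end{lemma}

\begin{proof}
With $U_N=w_N*|\phi|^2$, equations \eqref{hartree} and \eqref{omega} give
\[
f=(2+U_N(x)+U_N(y))k-2\nabla\omega(x-y)\cdot\big(\nabla\phi(x)\phi(y)-\phi(x)\nabla\phi(y)\big).
\]
The first term has norm at most $Cb$. Put $x=y+z$ in the last bracket. It vanishes at $z=0$, and the $L^2(dy)$ norm of its $z$-gradient is at most $\|\nabla^2\phi\|\|\phi\|_\infty+\|\nabla\phi\|_4^2\le Cb$. Since $\||z|\nabla\omega\|\le C$ by \eqref{omegab}, the bound on $f$ follows. The operator bound follows from $\|w_N\|_1\le C$.
\end{proof}

Set
\[
Y_0=Z_0+k/N,\qquad Y_1=e^BZ_1e^{-B},\qquad Y_2=e^BZ_2e^{-B}-k.
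\]
Then \eqref{shift} becomes $e^B\W^*a_xa_y\W e^{-B}=Y_2+\sqrt NY_1+NY_0$, and $v_NY_0=w_NZ_0$. Define
\begin{equation}\label{QN}
\begin{split}
Q_l={}&\frac{\lambda^{-l/2}}2\sum_{i+j=l+2}\int v_N(x-y)Y_i^*Y_j\,dxdy\\
&-1_{l=0}\Big(\int_0^1e^{sB}\big(\PP(Sk)+\PP(Sk)^*\big)e^{-sB}\,ds+\tau(t)\Big),
\end{split}
\end{equation}
where the real number $\tau(t)$ is chosen so that $\la\Omega,Q_0\Omega\ra=0$.

\begin{lemma}
The forms \eqref{QN} are admissible, uniformly for large $N$.
\end{lemma}

\begin{proof}
We have $e^Ba_xe^{-B}=a_x+c_x$, where $c_x=\int(p(x,y)a_y+u(x,y)a_y^*)\,dy$, with $u={\rm sh}(k)=k+k\bar kk/3!+\cdots$ and $p={\rm ch}(k)-1=k\bar k/2!+\cdots$. Since $\|k\|\le C$ and $\|k(x,\cdot)\|\le C|\phi(x)|$, these series give
\[
\|u(x,\cdot)\|+\|p(x,\cdot)\|\le C|\phi(x)|,\qquad|(u-k)(x,y)|\le C|\phi(x)||\phi(y)|.
\]
Moreover,
\begin{align*}
Y_1&=\phi(x)(a_y+c_y)+\phi(y)(a_x+c_x),\\
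Y_2&=a_xa_y+c_xa_y+c_ya_x+c_xc_y+(u-k)(x,y).
\end{align*}
Put each $Y_j$ in normal order; its degree is at most $j$. Regard the kernel of a monomial with $i'$ creation and $j'$ annihilation operators as a map
\[
\F_{j'}\to L^2(v_N(x-y)\,dxdy)\otimes\F_{i'}.
\]
Since $\int v_N(x-y)|\phi(x)|^2|g(y)|^2\,dxdy\le Cb^2\|g\|^2$, all these maps have norm at most $Cb\le Cb^{1/2}$, except that of $a_xa_y$. For that one, $v_N\le C\lambda|x|^{-2}$ bounds the image of $g$ by $C\lambda^{1/2}\|g\|_t$.

By Wick's theorem, each form in the normal ordering of $\int v_NY_i^*Y_j$ is an inner product of the images of two such maps, tensored with identities, up to a permutation of variables. No contraction involves the term $a_xa_y$, which has no creation operator. So \eqref{adm} holds with a loss of $\lambda^{1/2}$ for each factor $a_xa_y$ or $a_x^*a_y^*$. In $Q_1$ and $Q_2$ the factor $\lambda^{-l/2}$ compensates for this loss.

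In $Q_0$, the terms with a loss are $\PP(w_NZ_0)$ and its adjoint. By Lemma \ref{Sk}, subtracting $\PP(Sk)$ and its adjoint leaves kernels of $L^2$ norm at most $Cb$. Finally, $e^{sB}\PP(Sk)e^{-sB}-\PP(Sk)$ is a scalar plus a quadratic expression. Each of its kernels is a composition of $Sk$ with bounded operators, one of which has Hilbert--Schmidt norm at most $C$. These kernels also have $L^2$ norm at most $Cb$. The scalars are removed by $\tau$. The forms \eqref{QN} are symmetric by construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scaled}]
For fixed $N$ the potential is bounded, and all vectors below lie in the domain of every power of $\N$. Both $e^{-it\Delta}\phi$ and $e^{-it(\Delta_x+\Delta_y)}k$ are locally absolutely continuous in $L^2$. We may thus differentiate $e^B\W^*e^{-itH_N}\Psi_0$ in the interaction picture, as in Section \ref{sec:err}.

Because $v_NY_0=w_NZ_0$, the equation for $\phi$ cancels the terms $Y_1^*Y_0$ and $Y_0^*Y_1$. The derivative of $e^B$ produces the integral in the second line of \eqref{QN}. The remaining real scalars can be put into a phase $\chi_N$. Since $N^{-l/2}=\eps^l\lambda^{-l/2}$, the vector
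\[
\Phi=e^{-i\chi_N}e^B\W^*e^{-itH_N}\Psi_0
\]
solves $i\partial_t\Phi=(\K+Q(\eps))\Phi$, with $\Phi(0)=\Pin$.

Since $v_N\le CN^3$, we have $\|(Q(\eps)\Phi)^{(n)}\|\le CN^C$ for $n\le N$. Then \eqref{Jineq} gives \eqref{local}, because $N$ is a fixed power of $\eps^{-1}$. The vector $\Pin$ is a Bogoliubov transform of the vacuum, so it equals $e^{-B(k')}\Omega$ up to a phase, where $\|k'\|^2\le\la\Pin,\N\Pin\ra\le C$. By \eqref{gauss}, $\|\Pin\|_\alpha\le C$ uniformly in $N$. Proposition \ref{compare} completes the proof.
\end{proof}

\section{Lower bounds}\label{sec:low}

Assume the hypotheses of Theorem \ref{lower}. We use the standard description of the quadratic evolution, valid for $v^2\le C(1-\Delta)$ and $\phi_0\in H^1$; see \cite{GV79} and \cite[Theorem 2.2]{BKS}. The unitary propagator $U(t)$ of $\K+Q_0$ is a Bogoliubov transformation, and so preserves the domains of the powers of $\N$. It satisfies $U(t)A(f(0))U(t)^*=A(f(t))$ whenever
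\begin{equation}\label{lin}
i\partial_tf+\Delta f=(v*|\phi|^2)f+2\big(v*\Re(\bar\phi f)\big)\phi.
\end{equation}
One solution of \eqref{lin} is $i\phi$. Let $\zeta$ be the solution with $\zeta(0)=\phi_0$, and put $g=(\phi-\zeta)/2$. Then
\begin{equation}\label{bdef}
\mathsf b:=Ua(\bar\phi_0)U^*=a(\overline{\phi-g})+a^*(g).
\end{equation}
Duhamel's formula gives $g(t)=it(v*|\phi_0|^2)\phi_0+o(t)$ in $L^2$. Since $v\ge0$ is positive near the origin, $g(t)\ne0$ for small $t>0$. The argument below works whenever $g(t)\ne0$.

\begin{lemma}\label{top}
We have $\Phi_m\in U\F_{\le3m}$. The component of $\Phi_m$ in $U\F_{3m}$ has norm at least $\sqrt{m!}\,(\|g\|^2/2)^m$.
\end{lemma}

\begin{proof}
By \eqref{coefb} and $|v|\le C/|x|$, the source terms in \eqref{hier} are locally integrable in $\F$, also after multiplication by any power of $\N$. So Duhamel's formula with $U$ applies, and $\Phi_0=U\Omega$. In the grading $\F=\bigoplus U\F_n$, the operator $Z_j$ changes the degree by at most $j$. Thus $Q_1$ and $Q_2$ change it by at most three and four. The first assertion follows by induction, and $Q_2\Phi_{m-2}$ does not reach degree $3m$.

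Let $\gamma_m=\la(\mathsf b^*)^{3m}\Phi_0,\Phi_m\ra$. Since $Q_1$ is cubic, $q=[\mathsf b,[\mathsf b,[\mathsf b,Q_1]]]$ is a scalar. Also $\mathsf b^j\Phi_{m-1}=0$ for $j>3m-3$. Therefore
\[
i\dot\gamma_m=\la\Phi_0,\mathsf b^{3m}Q_1\Phi_{m-1}\ra=\binom{3m}3q\,\gamma_{m-1}.
\]
As $\gamma_0=1$ and $\gamma_m(0)=0$ for $m\ge1$, we get $\gamma_m=(3m)!\,\gamma_1^m/(6^mm!)$. The vector $(\mathsf b^*)^{3m}\Phi_0$ lies in $U\F_{3m}$ and has norm $\sqrt{(3m)!}$. The lemma follows from $(3m)!\ge(m!)^3$ and the identity $\Re\gamma_1=-3\|g\|^2$, proved in the Appendix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
By \eqref{gevrey} with $m+1$ in place of $m$, the limit in the theorem is $\|\Phi_m(t)\|$. Lemma \ref{top} bounds it from below.

Let $\Phi=e^{-iN\chi_0}\W^*e^{-itH_N}\Psi_0$ and $\Phi'=\sum_{j<m}N^{-j/2}\Phi_j$, so that $E_m=\|\Phi-\Phi'\|$. If $m>C_1N$, with $C_1$ a large integer, Lemma \ref{top} gives $\|\Phi'\|\ge2$, and so $E_m\ge1$. We may thus assume that $\Phi'\in U\F_{\le d}$, where $d=3C_1N$.

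For a unit vector $f$ and real $z$, put $F_\psi(z)=\la e^{za^*(f)}\Omega,\psi\ra$. Then $|F_\psi(z)|\le e^{z^2/2}\|\psi\|$. The Gaussian vector $\Phi_0$ has the form $c_*e^{\PP(h)}\Omega$, with $c_*\ne0$. Here $h\ne0$, because $\mathsf b\Phi_0=0$ whereas $\mathsf b\Omega\ne0$. Choose $f$ so that $s=\frac12\la f\otimes f,h\ra>0$. An annihilation operator acts on $\Phi_0$ as a creation operator, and a creation operator multiplies $F_\psi$ by a multiple of $z$. Hence
\[
F_{\Phi'}(z)=P(z)e^{sz^2},
\]
where $P$ is a polynomial of degree at most $d$. We may assume that $E_m\le|c_*|/4$. Since $\Phi\to\Phi_0$, it follows that $|P(0)|\ge|c_*|/2$ for large $N$. Chebyshev's extremal inequality gives $|P(0)|\le6^d\max_{[R,2R]}|P|$. With $R=K\sqrt N$, there is thus a point $z\in[R,2R]$ at which
\[
|F_{\Phi'}(z)|\ge\tfrac12|c_*|\,6^{-3C_1N}e^{sK^2N}.
\]

The exact state has Poisson number distribution with mean $N$. By Cauchy--Schwarz in each slot, its overlap with $e^{-A(f')}\Omega$ is at most $\exp(-(\|f'\|-\sqrt N)^2/2)$. Take $f'=\sqrt N\phi+zf$. For $K\ge2$ we get
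\[
|F_\Phi(z)|\le e^{z^2/2-(z-2\sqrt N)^2/2}\le e^{4KN}.
\]
For $K$ large, independently of $m$ and $N$, we conclude that
\[
1\le|F_{\Phi'}(z)-F_\Phi(z)|\le e^{2K^2N}E_m.\qedhere
\]
\end{proof}

\appendix

\section{Computation of the cubic correction}

We use the notation of Section \ref{sec:low}, and compute $\Re\gamma_1$ from the conservation of $\N$. Let $\eps=N^{-1/2}$ and
\[
X=a(\bar\phi)+a^*(\phi)=\mathsf b+\mathsf b^*,\qquad X_N=\eps\W^*(\N-N)\W=X+\eps\N.
\]
In the state $\Phi$, the operator $X_N$ has a standardized Poisson distribution. Thus
\[
\la\Phi,(X_N^3-3X_N)\Phi\ra=\eps,\qquad\|(X_N^3-3X_N)\Phi\|\le C.
\]
By \eqref{coefb}, the second bound also holds for $\Phi_0+\eps\Phi_1$, and this vector differs from $\Phi$ by $O(\eps^2)$. We may therefore substitute it in the first identity and compare the coefficients of $\eps$. Since $(X^3-3X)\Phi_0=(\mathsf b^*)^3\Phi_0$, we get
\[
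2\Re\gamma_1+\la X^2\N+X\N X+\N X^2-3\N\ra_0=1,
\]
where $\la\cdot\ra_0$ is the expectation in $\Phi_0$. As $[X,[X,\N]]=-2$, this expectation equals $3(\la X\N X\ra_0-\la\N\ra_0)-2$. By \eqref{bdef}, $\mathsf b\Phi_0=0$ and $[\mathsf b,\mathsf b^*]=\|\phi-g\|^2-\|g\|^2=1$, we have
\[
\la X\N X\ra_0-\la\N\ra_0=[\mathsf b,[\N,\mathsf b^*]]=\|\phi-g\|^2+\|g\|^2=1+2\|g\|^2.
\]
Hence $\Re\gamma_1=-3\|g\|^2$.

\end{document}
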